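\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathcal R}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathbf e}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{On the cohomology of the Feigin-Tipunin bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
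\keywords{Vertex operator algebra, quantum group, screening operator}

\begin{abstract}
We express the cohomology of the Feigin-Tipunin bundles, for all weights and in all degrees, through the cohomology of line bundles for Lusztig's quantum group. In degree zero this realizes the geometric modules over the logarithmic $W$-algebra $W(p)_Q$ as kernels of screening operators, with no condition on the weight.
\end{abstract}
\maketitle

\section{Introduction}

Feigin and Tipunin \cite{FT} proposed a construction of the logarithmic $W$-algebra $W(p)_Q$, the higher rank version of the triplet $W$-algebra \cite{AM}, from bundles of lattice vertex algebra modules on a flag variety. In the simply-laced case, Sugimoto \cite{S1} proved that the sections of the vacuum bundle form $W(p)_Q$ and decomposed the sections of the other bundles. He showed that the latter fill the kernel of the narrow screening operators only under a condition on the weight. His results on higher cohomology \cite{S1} and on irreducibility \cite{S2} require the weight to lie in the closed fundamental alcove. Li and Sugimoto \cite{LS} treated non-simply-laced types under the analogous conditions. They observed that the theory resembles modular representation theory and expected a quantum group to explain this.

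Here we remove the conditions on the weight by identifying the bundles themselves in terms of the quantum group.

Let $\mathfrak g$ be a simple Lie algebra with lacing number $r^\vee$, and let $p\in r^\vee\Z_{\geq2}$. For simply-laced $\mathfrak g$ this allows every $p\geq2$. Let $G$ be the simply-connected group, $B$ its negative Borel subgroup, and $Q$, $P$, $P^\vee$ the root, weight and coweight lattices. Write $\R_\beta$ for the irreducible $G$-module of highest weight $\beta$, and $\F_\gamma$ for the Fock module of momentum $\gamma/\sqrt p$. For $\chi\in P^\vee$, the long screening operators $f_i$ make
\[
V_\chi=\bigoplus_{\mu\in P}\F_{\chi-p\mu}
\]
a $B$-module in which $\F_{\chi-p\mu}$ has weight $\mu$. The \emph{Feigin-Tipunin bundle} is $\xi_\chi=G\times_BV_\chi$. Let $\Phi_\chi\colon H^0(\xi_\chi)\to V_\chi$ be evaluation at the base point, and let $\mathcal W_0=\bigcap_i\ker f_i|_{\F_0}$.

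In the notation of \cite{S1}, $\xi_\chi$ is the sum over $\hat\lambda$ of the bundles $\xi_\lambda(\mu)$ with $\chi=\sqrt p\bar\lambda+p\mu$. The centre of $G$ separates the summands, so our results apply to each of them. The untwisted bundles $\xi_\lambda$ correspond to \emph{restricted} $\chi$ (Section \ref{notation}).

Let $U$ be Lusztig's quantum group of the Langlands dual of $\mathfrak g$ at $\zeta=e^{\pi\ii/p}$. Let $u\supset u^+$ be the small quantum group and its positive part. Write $L(\chi)$ for the simple $U$-modules and $H^n_\zeta(\chi)$ for the quantum line bundle cohomology. The integrals $X_i$ of the narrow screening currents over the unit circle are bounded operators, and $E_i\mapsto X_i$ defines a representation $\pi$ of $u^+$. For restricted $\nu$, let $\mathfrak a_\nu\subseteq\mathfrak m_\nu$ be the annihilators in $u^+$ of the lowest weight vectors of $H^0_\zeta(\nu)^*$ and $L(\nu)^*$. For $\mathfrak a=\mathfrak a_\nu,\mathfrak m_\nu$ put
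\[
\Ker(\mathfrak a)=\{v\in V_\nu\mid \pi(\mathfrak a)v=0\},\qquad \mathcal L_\nu=\Ker(\mathfrak m_\nu).
\]

\begin{mthm}
There is a graded $U$-module $\M$, with finite-dimensional projective graded pieces, such that the exact functor $\Psi(N)=(N\otimes\M)^u$ is faithful and the following hold.
\begin{enumerate}
\item For all $\chi\in P^\vee$ and $n\geq0$, there is an isomorphism of graded $G$-modules
\[
H^n(\xi_\chi)\simeq\Psi(H^n_\zeta(\chi)).
\]
\item For every restricted $\nu$, the map $\Phi_\nu$ is an isomorphism of $H^0(\xi_\nu)$ onto $\Ker(\mathfrak a_\nu)$. The subspace $\mathcal L_\nu$ is a $G$-stable $W(p)_Q$-submodule of it and contains every $\R_\beta$.
\item Every composition series of $H^n_\zeta(\chi)$ induces a filtration of $H^n(\xi_\chi)$ by $G\times\mathcal W_0$-submodules. A composition factor $L(\nu+p\beta)$, with $\nu$ restricted, gives the subquotient $\R_\beta\otimes\mathcal L_\nu$.
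\end{enumerate}
\end{mthm}

The ideal in (2) is explicit. With $\nu_i=(\nu,\alpha_i)$,
\[
\mathfrak a_\nu=u^+\cap\sum_i\sum_{n>\nu_i}U^+E_i^{(n)}.
\]
The module $W(p,\lambda)_Q$ of \cite{S1} is cut out by the elements $E_i^{\nu_i+1}\in\mathfrak a_\nu$ alone (Proposition \ref{rankone}). Thus (2) supplies the screening operators that are missing when the condition in \cite[Main Theorem (2)]{S1} fails. For $\nu=0$ it recovers the description of $W(p)_Q$.

We record two consequences. The first contains the vanishing and the character formula stated in \cite{FT}.

\begin{thm}\label{thm1}
If $H^n_\zeta(\chi)=0$, then $H^n(\xi_\chi)=0$. Otherwise $H^n(\xi_\chi)$ contains every $\R_\beta$. In particular, for dominant $\chi$ we have $H^n(\xi_\chi)=0$ for $n>0$, and
\[
\ch H^0(\xi_\chi)=\frac1{\eta(q)^{l}}\sum_{\beta\in P_+}\ch\R_\beta\sum_{\sigma\in W}(-1)^{l(\sigma)}q^{\frac1{2p}|\chi+\rho^\vee-p\sigma(\beta+\rho)|^2}.
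\]
\end{thm}

The second shows that two conjectures of \cite{S1} fail outside the alcove.

\begin{thm}\label{thm2}
Let $\mathfrak g$ be simply-laced, of rank $l$.
\begin{enumerate}
\item Let $\nu$ be restricted and $H^0_\zeta(\nu)$ reducible; an example is $\mathfrak g=\mathfrak{sl}_3$, $p=3$, $\nu=\rho$. Then each summand $H^0(\xi_\lambda)$ of $H^0(\xi_\nu)$ is a reducible $W(p)_Q$-module, and the multiplicity space of each $\R_\beta$ is a reducible $\mathcal W_0$-module. This disproves \cite[Conjecture 4.22 (1), (2)]{S1}.
\item If $l\geq3$ and $p\geq3$, then $H^1(\xi_{\sigma(\nu+\rho)-\rho})\neq0$ for some restricted $\nu$ and some $\sigma\in W$ of length $3$. This disproves the Borel-Weil-Bott type isomorphism of \cite[Conjecture 4.7]{S1}.
\end{enumerate}
\end{thm}

\begin{rmk}
We do not prove that the summands of $\mathcal L_\nu$ are irreducible. In (3) we identify the subquotients over $G\times\mathcal W_0$, as in \cite[Main Theorem (3)]{S1}, and not over $W(p)_Q$. The value $p=r^\vee$, which is allowed in \cite{LS}, is not covered. No equivalence of module categories is used or claimed.
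\end{rmk}

Section \ref{pre1} collects known results and three lemmas on $U$-modules. Section \ref{pre2} constructs $\M$, and Section \ref{proofs} proves the theorems. One estimate is postponed to the Appendix.

The key step is to integrate the narrow screening currents over arbitrary arcs of the circle. Each arc gives an action of $U^+$, divided powers included, and joining arcs corresponds to the coproduct. Rotation moves the base point of the circle, and the quasi-$R$-matrix moves it back. This defines a one-parameter group on a coinduced module, and $\M$ is its space of finite-energy vectors. We then extend the action on $\M$ to $U$ and recognize the divided powers of the $F_i$ as the long screening operators.

Several ingredients come from earlier work. Quantum group relations for screening operators go back to \cite{BMP}; see also \cite{ST}. Lentner \cite{Le} proved the Nichols algebra relations for the operators $X_i$ by a different method, and discussed their conjectural extension to Lusztig's quantum group. Divided powers of screening operators appear in rank one in \cite{TW}. The boundedness of $X_i$ is taken from \cite{R} and from \cite{TL}, which follows Wassermann. The construction of divided powers adapts Lyons' extension theorem \cite{Ly}. The reduction to rank one follows the pattern of \cite{CPS,S1,LS}.

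\section{Preliminaries I}\label{pre1}

\subsection{Notation}\label{notation}
We normalize the invariant form so that long roots have square length $2$. The symbols $l$, $\alpha_i$, $\omega_i$, $\rho$, $\rho^\vee$, $P_+$, $W$ have their usual meaning, $c_{ij}=(\alpha_i^\vee,\alpha_j)$, and $B^+$ is the Borel subgroup opposite to $B$. Put
\[
p_i=\tfrac p2(\alpha_i,\alpha_i)\geq2,\qquad \rho_p=p\rho-\rho^\vee,\qquad \gamma_i=(\gamma,\alpha_i)\quad(\gamma\in P^\vee).
\]
Then $p\alpha_i=p_i\alpha_i^\vee$, and $\gamma\in pP$ if and only if $p_i\mid\gamma_i$ for all $i$. We call $\nu\in P^\vee$ \emph{restricted} if $0\leq\nu_i<p_i$ for all $i$.

\subsection{Fock modules}
Let $\F=\bigoplus_{\gamma\in P^\vee}\F_\gamma$. The generator $|\gamma\rangle$ of $\F_\gamma$ has conformal weight
\[
\Delta_\gamma=\frac{|\gamma-\rho_p|^2-|\rho_p|^2}{2p},
\]
so each $L_0$-eigenspace $\F[\Delta]$ is finite-dimensional. Characters are taken with respect to $q^{L_0-c/24}$. For $\delta\in P^\vee$ we use the vertex operator without cocycle, which acts on $\F_\gamma$ by
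\[
Y_\delta(z)=e^\delta z^{(\delta,\gamma)/p}\exp\Big(\sum_{n>0}\frac{\delta_{(-n)}z^n}{n\sqrt p}\Big)\exp\Big(-\sum_{n>0}\frac{\delta_{(n)}z^{-n}}{n\sqrt p}\Big).
\]
For $|z|>|w|$ we have
\begin{equation}\label{ope}
Y_\delta(z)Y_{\delta'}(w)=(z-w)^{(\delta,\delta')/p}:\!Y_\delta(z)Y_{\delta'}(w)\!:.
\end{equation}

The \emph{narrow screening current} $S_i=Y_{-\alpha_i^\vee}$ is primary of weight $1$. The algebra $W(p)_Q$ is the joint kernel of the operators $\Res S_i$ on the lattice vertex algebra $\bigoplus_{\beta\in Q}\F_{p\beta}$. The long screening operator $f_i$ is $\Res Y_{p\alpha_i}$ times a cocycle, which is a nonzero scalar on each $\F_\gamma$. The $f_i$ commute with $L_0$ and satisfy the Serre relations \cite{FT,S1,LS}.

For $\mathfrak{sl}_2$ we identify $P^\vee$ with $\Z$. In general, each $i$ gives a factorization
\begin{equation}\label{factor}
\F_\gamma=\F_{\gamma_i}\otimes\F_\gamma^\perp,
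\end{equation}
where the first factor belongs to the $\mathfrak{sl}_2$ theory with parameter $p_i$. The currents $S_i$ and $Y_{p\alpha_i}$ act only on that factor.

\begin{thm}[{\cite{FF}, \cite[Theorems 1.1, 1.2]{AM}, \cite[Theorem 3.14]{S1}}]\label{virasoro}
Let $\mathfrak g=\mathfrak{sl}_2$ and $0\leq\nu<p$. For $r\geq0$, let $L_{\nu,r}$ be the simple Virasoro module of lowest weight $\Delta_{\nu-pr}$. The Virasoro socle of $V_\nu$ is a $B$-submodule
\[
\Sigma_\nu\simeq\bigoplus_{r\geq0}\R_r\otimes L_{\nu,r}.
\]
If $\nu=p-1$, then $V_\nu=\Sigma_\nu$. Otherwise put $\nu'=p-2-\nu$. Then the narrow screening operator of \cite{S1} maps $\F_n\subset V_\nu$ to $\F_{n-2\nu-2}$ and induces an isomorphism $V_\nu/\Sigma_\nu\simeq\Sigma_{\nu'}\otimes\C_{-1}$ of modules over $B$ and the Virasoro algebra.
\end{thm}

The $L_{\nu,r}$ are pairwise non-isomorphic. The theorem shows that $\ker f|_{\F_0}$ is the Virasoro subalgebra. For general $\mathfrak g$ it follows that $\mathcal W_0\subset\mathrm{Vir}\otimes\F_0^\perp$ in each factorization \eqref{factor}, and hence $\mathcal W_0\subset W(p)_Q$.

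\subsection{The quantum group}
We follow \cite{L}, with Cartan datum $i\cdot j=(\alpha_i^\vee,\alpha_j^\vee)$ and $v=\zeta$. Put $\zeta_i=e^{\pi\ii/p_i}$. All modules are graded by $P^\vee$. The generator $E_i$ has weight $\alpha_i^\vee$, and $K_i$ acts on the weight $\gamma$ by $\zeta_i^{\gamma_i}$. We have
\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,
\]
and, for a vector $m$ of weight $\gamma$,
\begin{equation}\label{FE}
F_iE_i^{(n)}m=E_i^{(n)}F_im-[\gamma_i+n-1]_iE_i^{(n-1)}m.
\end{equation}

Let $u^+$, $u^-$, $u$ be generated by the $E_i$, by the $F_i$, and by both. Let $U^\sharp$ be generated by $U^+$, $u^-$ and the toral part. A \emph{$B_\zeta$-module} is a locally finite graded $U^-$-module. For a module $M$, write $M^{u^-}$ for the joint kernel of the $F_i$. Write $M^{u^{\leq0}}$ for its part with weights in $pP$, and $M^u$ for the joint kernel of the $E_i$ on $M^{u^{\leq0}}$.

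We use the following facts. Our assumption on $p$ implies the hypotheses of \cite[35.1.2]{L}.

\begin{enumerate}
\item[(Q1)] \cite[Chapter 35]{L} The algebra $u^+$ is a local Frobenius algebra, and $U^+$ is free over it. The space $U^+$ is the product of $u^+$ and the subalgebra generated by the $E_i^{(p_i)}$. The $E_i$ generate the same left and right ideal of $U^+$. The same holds for $U^-$.

\item[(Q2)] \cite[33.2, 35.1]{L} Quantum Frobenius $R\mapsto R^{[1]}$ identifies $G$-modules with the integrable $U$-modules $M$ such that $M=M^u$. The weight $\mu$ becomes $p\mu$. The generators $e_i,f_i$ become $E_i^{(p_i)},F_i^{(p_i)}$, up to signs that depend only on $i$ and the weight. The same holds for $B$ and $B^+$. Thus $M^u$ is a $B^+$-module for a finite-dimensional $U^\sharp$-module $M$, and $M^{u^{\leq0}}$ is a $B$-module for a $B_\zeta$-module $M$.

\item[(Q3)] \cite{N} For restricted $\nu$ and $\beta\in P_+$ we have $L(\nu+p\beta)\simeq\R_\beta^{[1]}\otimes L(\nu)$. The simple $u$-modules are the $L(\nu)\otimes\C_{p\mu}$. The Steinberg module $\St=L(\rho_p)$ is self-dual, projective over $U$ and $u$, and free of rank one over $u^+$. There are enough projective $U$-modules, and they coincide with the injective ones.

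\item[(Q4)] \cite{APW,A,RH} Induction from $B_\zeta$-modules to $U$-modules satisfies the tensor identity, and $H^n_\zeta(\chi)=R^n\Ind\C_\chi$ is finite-dimensional. For dominant $\chi$ it vanishes if $n>0$, the socle of $H^0_\zeta(\chi)$ is $L(\chi)$, and
\[
H^0_\zeta(\chi)^*\simeq U^+\Big/\sum_i\sum_{n>\chi_i}U^+E_i^{(n)}.
\]
Consequently, $\Ext$ groups between $U$-modules can be computed over either Borel subalgebra. In particular, a weight-preserving $U^+$-linear map between finite-dimensional $U$-modules is $U$-linear.
\end{enumerate}

Let $r\colon U^+\to U^+\otimes U^+$ be the twisted coproduct, written $r(x)=\sum x'\otimes x''$. It is an algebra map for the product
\[
(x_1\otimes x_2)(y_1\otimes y_2)=\zeta^{(|x_2|,|y_1|)}x_1y_1\otimes x_2y_2,
\]
where $|x|$ is the weight of $x$. We have $r(E_i^{(n)})=\sum_k\zeta_i^{k(n-k)}E_i^{(k)}\otimes E_i^{(n-k)}$. The quasi-$R$-matrix $\Theta=1\otimes1+\cdots$ satisfies \cite[4.1, 4.2]{L}
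\begin{equation}\label{theta}
\Delta(x)\Theta=\Theta\bar\Delta(x),\qquad(1\otimes r)\Theta=\Theta_{12}\Theta_{13},
\end{equation}
where $\bar\Delta(E_i)=E_i\otimes1+K_i^{-1}\otimes E_i$. In the product formula for $\Theta$ over the positive roots, the coefficient of $F_\alpha^{(n)}\otimes E_\alpha^{(n)}$ is divisible by $[n]_\alpha!$. So at $v=\zeta$ the element $\Theta$ is a finite sum and lies in $u^-\otimes u^+$.

\subsection{Three lemmas on $U$-modules}

\begin{lemm}\label{projection}
Let $\nu$ be restricted, let $(N,\mathfrak a)$ be $(H^0_\zeta(\nu),\mathfrak a_\nu)$ or $(L(\nu),\mathfrak m_\nu)$, and let $M$ be a $U^\sharp$-module. Pairing with the lowest weight vector $v$ of $N^*$ identifies $(N\otimes M)^u$ with the space of $m\in M^{u^-}$ that have weights in $-\nu+pP$ and satisfy $\mathfrak am=0$. Under this identification $e_i$ acts as $\pm E_i^{(p_i)}$.
\end{lemm}

\begin{proof}
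Since $\nu_i<p_i$, we have $E_i^{(p_i)}v=0$, so $N^*=u^+v$ by (Q1). The elements of $(N\otimes M)^u$ of weight $p\mu$ are the $u$-maps $N^*\otimes\C_{p\mu}\to M$. This gives the first claim. The contraction $N^*\otimes(N\otimes M)^u\to M$ is $U^\sharp$-linear, and $E_i^{(p_i)}(v\otimes y)=\pm v\otimes E_i^{(p_i)}y$ for $y\in(N\otimes M)^u$. This gives the second.
\end{proof}

We call $e_i$ \emph{Lefschetz} on a finite-dimensional module if $e_i,h_i$ extend to an action of $\mathfrak{sl}_2$. Equivalently, $e_i^k$ maps the $h_i$-weight $-k$ bijectively to the $h_i$-weight $k$ for all $k\geq0$. This property is preserved by extensions and by changes of sign on weight spaces.

\begin{lemm}\label{extension}
Let $M$ be a finite-dimensional $U^\sharp$-module. Suppose that every $e_i$ is Lefschetz on $(\St\otimes N\otimes M)^u$ for all finite-dimensional $U$-modules $N$. Then $M$ extends uniquely to a $U$-module.
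\end{lemm}

\begin{proof}
We first show that the $B^+$-module $V=(\St\otimes N\otimes M)^u$ extends to $G$. Let $f_i$ complete the $i$-th triple, and let $j\neq i$. In $\operatorname{End}V$, the vector $e_j$ has $h_i$-weight $c_{ij}$ and is killed by $\operatorname{ad}(e_i)^{1-c_{ij}}$. So it is a lowest weight vector, that is, $[f_i,e_j]=0$. Then $f_j$ is a highest weight vector of $h_i$-weight $-c_{ij}$, which gives the remaining Serre relations.

Hence the source of the $U^\sharp$-map $(\St\otimes N)^*\otimes V\to M$ is a $U$-module. The map is onto for suitable $N$, because every simple $u$-module is a quotient of some projective module $(\St\otimes N)^*\otimes\C_{p\mu}$. Its kernel again satisfies the hypothesis, since a $B^+$-map between $G$-modules is a $G$-map. So $M$ is the cokernel of a $U^\sharp$-map between $U$-modules. That map is $U$-linear by (Q4), which also gives uniqueness.
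\end{proof}

\begin{lemm}\label{compare}
Let $M$ be a finite-dimensional $U$-module that is free over $u^-$. Then $M$ is projective, and there are $G$-isomorphisms
\[
H^n\big(G\times_B(\C_\chi\otimes M)^{u^{\leq0}}\big)\simeq(H^n_\zeta(\chi)\otimes M)^u,
\]
natural in $M$. For $n=0$ they are compatible with the evaluation maps.
\end{lemm}

\begin{proof}
Let $M'$ be a $B_\zeta$-module that is free over $u^-$. Injective $B_\zeta$-modules are also free over $u^-$ by (Q1), so an injective resolution of $M'$ splits over $u^-$. The functor $(\cdot)^{u^{\leq0}}$ is right adjoint to the exact functor $(\cdot)^{[1]}$, so it preserves injectives. Therefore, for every $G$-module $R$,
\begin{equation}\label{ext}
\Ext^n_{B_\zeta}(R^{[1]},M')\simeq\Ext^n_B\big(R,(M')^{u^{\leq0}}\big).
\end{equation}

Take $R=\C$ and $M'=N\otimes M$. By (Q4), $\Ext_U^n(N^*,M)=0$ for $n>\dim G/B$. So $M$ has finite injective dimension, and (Q3) shows that it is injective and projective.

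Now take $R=\R_\beta$ and $M'=\C_\chi\otimes M$. The modules $R^k\Ind M'=H^k_\zeta(\chi)\otimes M$ are injective. So the left side of \eqref{ext} is $\Hom_U(\R_\beta^{[1]},H^n_\zeta(\chi)\otimes M)$. The right side is the multiplicity space of $\R_\beta$ in the sheaf cohomology. For $n=0$ all these identifications are adjunctions.
\end{proof}

\section{Preliminaries II}\label{pre2}

\subsection{Screening operators on arcs}
Let $\HH_\gamma$ be the Hilbert completion of $\F_\gamma$ for the inner product with $h_{(n)}^*=h_{(-n)}$, $h$ real. Let $\HH$ be the algebraic direct sum of the $\HH_\gamma$. We give $\HH_\gamma$ the weight $-\gamma$ and put $T(t)=e^{\ii tL_0}$. Constants may depend on $\gamma$.

All intervals have length at most $2\pi$. We write $I<J$ if $\max I\leq\min J$ and $I\cup J$ lies in an interval of length $2\pi$. With $z^a=e^{\ii a\theta}$, define $X_i(I)$ by its matrix elements on $\F$:
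\[
X_i(I)=\int_IS_i(z)z\,d\theta.
\]

\begin{lemm}\label{bounded}
We have $\|X_i(I)\|\leq C|I|^{1/2}$ and $T(t)X_i(I)T(-t)=X_i(I+t)$. For $I<J$,
\[
X_i(J)X_j(I)=\zeta^{(\alpha_i^\vee,\alpha_j^\vee)}X_j(I)X_i(J).
\]
Moreover, $X_i(I)$ and $X_j(I)$ commute if $c_{ij}=0$, and $X_i(I)^2=0$ if $p_i=2$.
\end{lemm}

\begin{proof}
The charge of $S_i$ has square length $2/p_i\leq1$. Tensor $S_i$ with a vertex operator of an auxiliary boson of square length $1-2/p_i$. The result is a free fermion field, whose smeared operators are bounded by a multiple of the $L^2$-norm of the test function. Compressing to the lowest vectors of the auxiliary boson recovers $S_i$, up to a factor of modulus one. This gives the bound. The covariance holds because $S_i$ has weight $1$.

As $\tau\uparrow1$, the operator $\tau^{L_0}$ tends strongly to $1$. The matrix elements of $X_i(J)\tau^{L_0}X_j(I)$ are double integrals of \eqref{ope}, with $w$ replaced by $\tau w$. The integrand converges boundedly if the two arcs are disjoint, or if the exponent $a=(\alpha_i^\vee,\alpha_j^\vee)/p$ is non-negative. For $0<\arg z-\arg w<2\pi$, the factors $(z-w)^a$ and $(w-z)^a$ have the limits
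\begin{equation}\label{phase}
e^{\pm\pi\ii a/2}\,|z-w|^a(zw)^{a/2}.
\end{equation}
This proves the exchange relation for disjoint arcs, and the norm bound extends it to arcs that touch. The last two claims are the cases $a=0$ and $a=1$.
\end{proof}

For $0<s\leq1/10$ put
\[
\|v\|_s=\|v\|+\sup_{0<t\leq1}t^{-s}\|T(t)v-v\|.
\]
Let $\D\supset\F$ be the space of $v\in\HH$ with $\|v\|_s<\infty$ for some $s$. For $0<\vartheta<1$ we have
\begin{equation}\label{interp}
\|v\|_{\vartheta s}\leq C\|v\|^{1-\vartheta}\|v\|_s^\vartheta.
\end{equation}
We write $A_I=O(|I|^a)$ if, for every $\gamma$ and $s$, there are $s'>0$ and $C$ with $\|A_Iv\|_{s'}\leq C|I|^a\|v\|_s$ on $\HH_\gamma$. Since $\|X_i(I+t)-X_i(I)\|\leq C\min(t,|I|)^{1/2}$, we have
\begin{equation}\label{holder}
\|X_i(I)v\|_s\leq C|I|^{1/2-s}\|v\|_s.
\end{equation}
In particular $X_i(I)=O(|I|^{2/5})$.

A \emph{dyadic subinterval} of $I$ is obtained from $I$ by repeated halving; $I$ itself is one. The left and right halves of $J$ are denoted by $J_-$ and $J_+$. The following lemma is proved in the Appendix.

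\begin{lemm}\label{area}
Let $p_i=2$. The series $\zeta_i\sum_JX_i(J_-)X_i(J_+)$, taken over the dyadic subintervals of $I$ in order of length, converges to an operator $X_i^{(2)}(I)=O(|I|^{4/5})$. For adjacent $I<J$,
\[
X_i^{(2)}(I\cup J)=X_i^{(2)}(I)+\zeta_iX_i(I)X_i(J)+X_i^{(2)}(J).
\]
\end{lemm}

\begin{prop}\label{action}
There are representations $\pi_I$ of $U^+$ on $\D$ with $\pi_I(E_i)=X_i(I)$ and the following properties, for homogeneous $x,y$.
\begin{enumerate}
\item $\pi_I(x)=O(|I|^{2n/5})$ if $|x|$ has height $n$, and $T(t)\pi_I(x)T(-t)=\pi_{I+t}(x)$.
\item $\pi_J(x)\pi_I(y)=\zeta^{(|x|,|y|)}\pi_I(y)\pi_J(x)$ for $I<J$.
\item $\pi_{I\cup J}(x)=\sum\pi_I(x')\pi_J(x'')$ for adjacent $I<J$.
\item On $\F_\gamma$, in the sense of matrix elements,
\[
\pi_I(E_i^{(k)})=\int_{\substack{\theta_1<\dots<\theta_k\\ \theta_a\in I}}\ \prod_{a<b}|z_a-z_b|^{2/p_i}\prod_az_a^{1+(k-1-\gamma_i)/p_i}\,\mathsf E(z)\,d\theta,
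\]
where $\mathsf E(z)$ is $:\!S_i(z_1)\cdots S_i(z_k)\!:$ with the factors $z_a^{-\gamma_i/p_i}$ removed.
\end{enumerate}
\end{prop}

\begin{proof}
We construct $\pi_I$ by induction on the height $n$. For $n\leq2$ we use products of the $X_i(I)$, together with $\pi_I(E_i^{(2)})=X_i^{(2)}(I)$ when $p_i=2$. Lemmas \ref{bounded} and \ref{area} give (1)--(3) and multiplicativity in these degrees.

Let $x$ have height $n\geq3$. For adjacent $I<J$, let $c(I,J)$ be the sum of those terms $\pi_I(x')\pi_J(x'')$ in which both factors have positive height. Then $c(I,J)=O(|I\cup J|^{2n/5})$. By coassociativity and (3) in lower degrees,
\[
c(I,J)+c(I\cup J,K)=c(J,K)+c(I,J\cup K).
\]
Since $2n/5>1$, the sewing lemma \cite[Proposition 1]{Gb} applies in each of our operator norms. It gives a unique family $\pi_I(x)=O(|I|^{2n/5})$ with
\[
\pi_{I\cup J}(x)=\pi_I(x)+\pi_J(x)+c(I,J),
\]
which is (3). Repeated halving gives
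\begin{equation}\label{dyadic}
\pi_I(x)=\sum_{J\text{ dyadic in }I}c(J_-,J_+).
\end{equation}
The covariance in (1), and (2), follow from this series.

Let $x,y$ have positive heights with sum $n$. By (2), (3) and the multiplicativity of $r$, the difference $\pi_I(xy)-\pi_I(x)\pi_I(y)$ is additive in $I$. It is $O(|I|^{2n/5})$, so subdividing $I$ shows that it vanishes. This completes the induction.

For (4), a product $X_i(I_1)\cdots X_i(I_k)$ is the integral of \eqref{ope}, because the exponent $2/p_i$ is positive. By \eqref{phase}, the integrand in (4) is $\zeta_i^{k(k-1)/2}S_i(z_1)z_1\cdots S_i(z_k)z_k$. This proves (4) for $k=2$, $p_i>2$. In the other cases, the series \eqref{dyadic} and that of Lemma \ref{area} decompose the simplex according to the smallest dyadic interval containing all the points. Expanding repeatedly reduces (4) to products of operators $X_i(J)$.
\end{proof}

We put $\pi=\pi_{[0,2\pi]}$ and $X_i=\pi(E_i)$.

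\subsection{Commutation with the $W$-algebra}
For homogeneous $w\in W(p)_Q$, let $w_n$ be the mode that lowers $L_0$ by $n$. For a Laurent polynomial $g=\sum g_nz^n$ put $w[g]=\sum g_nw_n$. This operator acts on the direct product of the graded pieces of $\F$, which contains $\HH$.

\begin{lemm}\label{commute}
Let $w\in\mathcal W_0$ and $x\in U^+$. There is $m$ such that $w[g]\pi(x)v=\pi(x)w[g]v$ for all $v\in\F_\gamma$ and all $g$ divisible by $(z-1)^m$. For $w\in W(p)_Q\cap\F_{p\beta}$ and homogeneous $x\in u^+$, the same holds up to a nonzero scalar depending only on $\beta$, $|x|$ and $\gamma$.
\end{lemm}

\begin{proof}
We omit the cocycle from the field of $w$. This field is then local with $S_i$ up to the sign $(-1)^{(\beta,\alpha_i^\vee)}$, which we suppress.

\emph{Step 1: $x=E_i$.} Let $d$ be the conformal weight of $w$. The commutator formula gives
\[
[S_i(z),w[g]]=\sum_{j\geq0}\frac{(-1)^j}{j!}\partial_z^j\Big(g(z)z^{d-1}Y((S_i)_{(j)}w,z)\Big).
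\]
The term $j=0$ vanishes because $w\in W(p)_Q$. The other terms are finitely many total derivatives. They integrate to zero over $[0,2\pi]$ if $g$ vanishes to high enough order at $1$.

\emph{Step 2: products.} Suppose the claim holds with exponent $m$ for operators $A_1,\dots,A_k$ in the image of $\pi$. Let $0<\tau<1$. We have $w[g]\tau^{L_0}=\tau^{L_0}w[g(\tau z)]$. By the polynomial energy bounds for lattice vertex operators \cite[Appendix A]{Gui}, this operator is bounded from $\|\cdot\|$ to $\|\cdot\|_s$. So, for $g$ divisible by $(z-1)^m$, the identity
\[
w[g]A_j\tau^{L_0}=A_j\tau^{L_0}w[g(\tau z)]
\]
extends from $\F$ to $\HH$. For $g=g_0\prod_{j=0}^{k-1}(z-\tau^j)^m$ we obtain
\[
w[g]A_1\tau^{L_0}\cdots A_k\tau^{L_0}v=A_1\tau^{L_0}\cdots A_k\tau^{L_0}w[g(\tau^kz)]v.
\]
By \eqref{interp} we may let $\tau\uparrow1$. This proves the claim for $A_1\cdots A_k$, with exponent $km$.

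\emph{Step 3: $x=E_i^{(p_i)}$ and $w\in\mathcal W_0$.} Write $w$ as an element of $\mathrm{Vir}\otimes\F_0^\perp$. In the first factor of \eqref{factor}, replace $p_i$ by a real number $\kappa>p_i$, both in $S_i$ and in the Virasoro element. This deforms $w$ continuously to an element $w^\kappa$ killed by the residue of the deformed current.

Steps 1 and 2 remain valid, with $m$ independent of $\kappa$. So $w^\kappa[g]$ commutes with the $p_i$-th power of the deformed $X_i$. By \eqref{phase}, that power is the integral in Proposition \ref{action} (4), for $k=p_i$ and parameter $\kappa$, times the quantum factorial $[p_i]!$ at $e^{\pi\ii/\kappa}$. This factorial is nonzero, and the matrix elements of the integral are continuous in $\kappa$. Letting $\kappa\downarrow p_i$ proves Step 3.

The lemma now follows from (Q1) and Step 2.
\end{proof}

\subsection{The module $\M$}
Let $\widetilde\M$ be the graded $U^\sharp$-module coinduced from the $U^+$-module $(\D,\pi)$, and let $\ev\colon\widetilde\M\to\D$ be the canonical $U^+$-map. Sending $m$ to $y\mapsto\ev(ym)$ identifies $\widetilde\M$ with $\Hom(u^-,\D)$. The map $\ev$ identifies $\widetilde\M^{u^-}$ with $\D$.

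For a $U^\sharp$-module $M$, let $y\otimes A$ act on $\Hom(M,\D)$ by $\phi\mapsto A\circ\phi\circ\mathsf S^{-1}(y)$, where $\mathsf S$ is the antipode. Put $\Theta_I=(1\otimes\pi_I)\Theta$.

\begin{lemm}\label{rotation}
If $\phi\colon M\to\D$ is weight-preserving and $U^+$-linear, then so is $\Theta_{[0,t]}T(t)\phi$ for $0\leq t\leq2\pi$.
\end{lemm}

\begin{proof}
Fix $i$ and drop it from $E_i$ and $K_i$. For a family $a^{(n)}$ of divided powers and a formal variable $x$, put
\[
\e(a)=\sum_n\zeta_i^{-\binom n2}a^{(n)}x^n,\qquad\text{so that}\qquad\e(a)^{-1}=\sum_n(-1)^n\zeta_i^{\binom n2}a^{(n)}x^n.
\]
Let $I=[0,t]$ and $J=[t,2\pi]$. We use the families
\[
a^{(n)}=E^{(n)}\otimes1,\qquad b_{I'}^{(n)}=K^n\otimes\pi_{I'}(E^{(n)}),\qquad c^{(n)}=K^{-n}\otimes\pi_I(E^{(n)}),
\]
and $d^{(n)}=(1\otimes\pi_J)\Delta(E^{(n)})$. We have $\e(d)=\e(a)\e(b_J)$. By Proposition \ref{action} (3), $U^+$-linearity of $\phi$ means that $\e(a)\e(b_I)\e(b_J)\phi=\phi$ for all $i$.

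By covariance, $\psi=T(t)\phi$ satisfies $\e(d)\e(b_{I+2\pi})\psi=\psi$. Proposition \ref{action} (4) gives
\[
\pi_{I+2\pi}(E^{(n)})=\zeta_i^{2n(n-1)}\pi_I(E^{(n)})K^{2n}.
\]
Since $\psi$ has weight zero, $b_{I+2\pi}^{(n)}\psi=\zeta_i^{2n(n-1)}c^{(n)}\psi$. Comparing coefficients in $\e(b_{I+2\pi})\psi=\e(d)^{-1}\psi$, we get
\[
d^{(n)}\psi=(-1)^n\zeta_i^{n(n-1)}c^{(n)}\psi.
\]
This says that $\e(d)\psi=\e(c)^{-1}\psi$.

The first identity in \eqref{theta} reads $\e(a)\e(b_I)\Theta_I=\Theta_I\e(c)\e(a)$. By Proposition \ref{action} (2), $\Theta_I$ commutes with $\e(b_J)$. Hence
\[
\e(a)\e(b_I)\e(b_J)\Theta_I\psi=\Theta_I\e(c)\e(d)\psi=\Theta_I\psi.\qedhere
\]
\end{proof}

Applying the lemma to $\phi=\ev$ gives $U^\sharp$-endomorphisms $\widetilde T(t)$ of $\widetilde\M$. Explicitly, if $\Theta=\sum_ay_a\otimes x_a$, then
\begin{equation}\label{Tformula}
\ev(y\widetilde T(t)m)=\sum_a\pi_{[0,t]}(x_a)T(t)\ev(\mathsf S^{-1}(y_a)ym).
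\end{equation}
The second identity in \eqref{theta} gives $\Theta_{I\cup J}=\Theta_I\Theta_J$ for adjacent $I<J$. Hence $\widetilde T(t)\widetilde T(t')=\widetilde T(t+t')$ for $t+t'\leq2\pi$. The operators \eqref{Tformula} are triangular with invertible diagonal, so they extend to a one-parameter group. With $k=\dim u^-$, put
\[
\M[\Delta]=\{m\in\widetilde\M\mid(\widetilde T(t)-e^{\ii t\Delta})^km=0\text{ for all }t\},\qquad\M=\bigoplus_{\Delta\in\mathbb Q}\M[\Delta].
\]

\begin{prop}\label{free}
Each $\M[\Delta]$ is a finite-dimensional $U^\sharp$-module. It is free over $u^-$, and $\M[\Delta]^{u^-}=\F[\Delta]$.
\end{prop}

\begin{proof}
Each weight space of $\Hom(u^-,\HH)$ is a Hilbert space. Since $x_a\in u^+$, formula \eqref{Tformula} extends $\widetilde T$ to a strongly continuous group on it. This group preserves the finite filtration by the degree in $u^-$, and acts as $T(t)$ on the associated graded space.

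Let $d$ be a common denominator of the eigenvalues of $L_0$. Then $\widetilde T(2\pi d)$ is unipotent. So it equals $e^{2\pi d\mathsf N}$, where $\mathsf N$ is nilpotent and a polynomial in $\widetilde T(2\pi d)$. The group $e^{-t\mathsf N}\widetilde T(t)$ is periodic. Let $\Pi_\Delta$ be its Fourier projections.

On the associated graded space, $\Pi_\Delta$ is the spectral projection of $L_0$. So it maps $\Hom(u^-,\F[\Delta])$ bijectively onto its whole image. By \eqref{holder}, $\widetilde T(t)$ is locally uniformly bounded for $\|\cdot\|_s$, so this image lies in $\widetilde\M$. It is therefore $\M[\Delta]$, and
\[
\dim\M[\Delta]=\dim u^-\cdot\dim\F[\Delta].
\]
On $\widetilde\M^{u^-}=\D$ we have $\widetilde T(t)=T(t)$, so $\M[\Delta]^{u^-}=\F[\Delta]$. Over the local Frobenius algebra $u^-$, a module with this socle and this dimension is free.
\end{proof}

From now on we regard $\F$ as the subspace $\M^{u^-}$ of $\M$.

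\begin{prop}\label{Waction}
\begin{enumerate}
\item For $w\in\mathcal W_0$, each mode $w_n$ extends from $\F$ to a $U^\sharp$-endomorphism of $U^+\F\subseteq\M$.
\item Let $\mathfrak a=\mathfrak a_\nu$ or $\mathfrak m_\nu$. Then $\Ker(\mathfrak a)=\{v\in V_\nu\mid\mathfrak av=0\text{ in }\M\}$, and this is a $W(p)_Q$-submodule of $V_\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that $\sum_ax_av_a=0$, with $x_a\in U^+$ and weight vectors $v_a\in\F[\Delta]$. For $y$ in a basis of $u^-$, formula \eqref{FE} gives $yx_av_a=x_{a,y}v_a$, where $x_{a,y}\in U^+$ depends on $v_a$ only through its weight. Applying $\ev$ gives $\sum_a\pi(x_{a,y})v_a=0$.

Take $g=z^n(z-1)^m$ with $m$ large. By Lemma \ref{commute}, $\sum_a\pi(x_{a,y})w[g]v_a=0$ for all $y$. This means that $\sum_ax_aw[g]v_a=0$ in $\M$. Its component in $\M[\Delta-n]$ is $\pm\sum_ax_aw_nv_a$. So $xv\mapsto xw_nv$ is well defined. It commutes with $U^+$ by construction, and with $u^-$ by the formula for $yx_av_a$.

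(2) For a weight vector $v\in V_\nu$, the space $\mathfrak av\subset\M$ is stable under $u^-$. As $\ev$ is injective on $\M^{u^-}$, we have $\mathfrak av=0$ if and only if $\pi(\mathfrak a)v=0$. In particular $\Ker(\mathfrak a)$ is graded by weight and by $L_0$. For $v\in\Ker(\mathfrak a)$ homogeneous and $g$ as above, Lemma \ref{commute} gives $w[g]v\in\Ker(\mathfrak a)$. Hence $w_nv\in\Ker(\mathfrak a)$.
\end{proof}

\section{Proofs of main results}\label{proofs}

\subsection{The case of rank one}

\begin{prop}\label{rankone}
Let $\mathfrak g=\mathfrak{sl}_2$.
\begin{enumerate}
\item For $0\leq\nu\leq p-2$, the operator $E^{\nu+1}$ maps $V_\nu$ onto $\Sigma_{\nu'}$ with kernel $\Sigma_\nu$.
\item Each $\M[\Delta]$ extends to a $U$-module.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k\equiv n+1\pmod p$. By \eqref{FE}, $E^{(k)}$ maps $\F_n$ to $\F_{n-2k}$. By Proposition \ref{Waction} (1), it commutes with the Virasoro algebra. We claim that
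\begin{equation}\label{nonzero}
|n-2k\rangle\in E^{(k)}\F_n\qquad\text{if }k\geq n+1-p.
\end{equation}
In Proposition \ref{action} (4), the exponent of $z_a$ is then an integer $j\geq0$. The matrix elements $\langle n-2k|\mathsf E(z)v\rangle$ exhaust the symmetric polynomials in the $z_a^{-1}$. Choose a homogeneous $v$ that gives $\prod_az_a^{-j}$. Then
\[
\langle n-2k|E^{(k)}v\rangle=\int\prod_{a<b}|z_a-z_b|^{2/p}\,d\theta>0,
\]
which proves \eqref{nonzero}.

(1) Let $n=\nu-pm$. By Theorem \ref{virasoro}, the socle of $\F_n$ is the sum of the $L_{\nu,r}$ with $r\in|m|+2\Z_{\geq0}$. The quotient by the socle is the sum of the $L_{\nu',r}$ with $r\in|m+1|+2\Z_{\geq0}$, and it is isomorphic to the socle of $\F_{n-2\nu-2}$. The two socles have no common constituent. So $E^{\nu+1}$ kills the first socle and has its image in the second.

Given $r\in|m+1|+2\Z_{\geq0}$, put $k=\nu+1+p(r-m-1)/2$. Then \eqref{nonzero} gives $|\nu'-pr\rangle\in E^{(k)}\F_n$. Since $E^{(k)}$ is a nonzero multiple of $E^{(k-\nu-1)}E^{\nu+1}$, the image of $E^{\nu+1}$ contains $L_{\nu',r}$. This proves (1).

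(2) Let $Z_n$ be the baby Verma module with lowest weight $-n$. It is acyclic for $\Hom_u(-,\M)$ by Proposition \ref{free}, and $\Hom_u(Z_n,\M)=\F_n$. If $n\equiv-1\pmod p$, then $Z_n$ is simple. If $n\equiv\nu\pmod p$ with $\nu\leq p-2$, its simple quotient has the resolution
\[
\cdots\to Z_{n-2p}\to Z_{n-2\nu-2}\to Z_n,
\]
with maps given by $E^{\nu'+1}$ and $E^{\nu+1}$. By (1), $\Ext^1_u(L,\M)=0$ for all simple $L$. Hence $N\mapsto(N\otimes\M)^u$ is exact.

By Lemma \ref{projection}, $(L(\nu)\otimes\M)^u=\Sigma_\nu$ with $e=\pm E^{(p)}$, and $e$ commutes with the Virasoro algebra. The multiplicity space of $L_{\nu,r}$ in $\Sigma_\nu$ has the weights $-r,-r+2,\dots,r$, each once. We show that $|\nu-pr\rangle\in e^r\Sigma_\nu$.
\begin{itemize}
\item If $\nu=p-1$, apply \eqref{nonzero} with $n=\nu+pr$ and $k=pr$.
\item If $\nu\leq p-2$, apply it with $n=\nu'+p(r+1)$ and $k=\nu'+1+pr$. Here $E^{(k)}$ is a nonzero multiple of $(E^{(p)})^rE^{\nu'+1}$, and $E^{\nu'+1}\F_n\subset\Sigma_\nu$.
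\end{itemize}
So $e^r\neq0$ on that multiplicity space, and $e$ is Lefschetz on each graded piece of $\Sigma_\nu$.

By (Q3), $e$ is then Lefschetz on $(N\otimes\M[\Delta])^u$ for all simple $N$. By exactness this holds for all $N$, and Lemma \ref{extension} applies.
\end{proof}

\subsection{The action of $U$ on $\M$}
We return to general $\mathfrak g$. Put
\[
\M^i=\{m\in\M\mid F_jF_i^km=0\text{ for all }j\neq i,\ k\geq0\}.
\]
An element $m$ of $\M^i$ is determined by the vectors $\ev(F_i^km)$ with $k<p_i$. On $\M^i$, only the terms of $\Theta$ of weight $(-n\alpha_i^\vee,n\alpha_i^\vee)$ contribute to \eqref{Tformula}, and these form the rank one quasi-$R$-matrix. By \eqref{factor} and Proposition \ref{action} (4), $\M^i$ is therefore a direct sum of spaces $\M'\otimes\F_\gamma^\perp$. Here $\M'$ is the even or the odd weight part of the rank one module with parameter $p_i$, and $E_i^{(n)}$, $F_i$ act on $\M'$ only. By Proposition \ref{rankone}, $\M^i$ is a module over the $i$-th rank one quantum group.

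\begin{prop}\label{Umodule}
Each $\M[\Delta]$ extends to a projective $U$-module.
\end{prop}

\begin{proof}
Fix $i$ and a finite-dimensional $U$-module $N$. By Lemma \ref{projection}, $(\St\otimes N\otimes\M)^u$ is the part of $(N\otimes\M)^{u^-}$ with weights in $-\rho_p+pP$, and $e_i=\pm E_i^{(p_i)}$ on it.

Filter $N$ by bounding $\sum_{j\neq i}(\gamma,\omega_j)$ from above on its weights $\gamma$. The terms of the filtration are stable under $U^-$ and the $E_i^{(n)}$. On each subquotient $N'$, the $F_j$ with $j\neq i$ act by zero. Since $\M$ is free over $u^-$, the functor $(-\otimes\M)^{u^-}$ is exact. So $(N\otimes\M)^{u^-}$ is filtered with subquotients
\[
(N'\otimes\M)^{u^-}=\ker\big(F_i|_{N'\otimes\M^i}\big).
\]
By \eqref{FE}, $E_i^{(p_i)}$ preserves this filtration in the weights $-\rho_p+pP$.

Now $N'\otimes\M^i$ is a module over the rank one quantum group. By Lemma \ref{projection} in rank one, the part of $\ker F_i$ in these weights is a direct summand of the $SL_2$-module $(\St\otimes N'\otimes\M^i)^u$ of the rank one theory. Hence $e_i$ is Lefschetz on each subquotient, and so on $(\St\otimes N\otimes\M[\Delta])^u$. Lemmas \ref{extension} and \ref{compare} finish the proof.
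\end{proof}

\subsection{The long screening operators}
By (Q1), $F_i^{(p_i)}$ preserves $\F=\M^{u^-}$.

\begin{prop}\label{long}
On each $\F_\gamma$, the operator $F_i^{(p_i)}$ is a nonzero multiple of $f_i$.
\end{prop}

\begin{proof}
In rank one, let $\varphi_n\colon\F_n\to\F_{n+2p}$ be the operator $F^{(p)}$. By (Q4), the inclusion $\M^i\subset\M$ commutes with $F_i^{(p_i)}$. So $F_i^{(p_i)}=\varphi_{\gamma_i}\otimes1$ in \eqref{factor}, and it suffices to determine $\varphi$ for every $p\geq2$.

Apply this to $\mathfrak{sl}_3$ with the same $p$. If $p\mid\gamma_2$, then $E_2$ maps $\F_\gamma$ into $\F$ by \eqref{FE}. It acts there as $X_2$ and commutes with $F_1^{(p)}$. In the factorization for $i=1$ we have $S_2(z)=Y_1(z)\otimes Y^\perp(z)$, where $Y^\perp$ has nonzero charge. The matrix elements of $Y^\perp(z)$ produce every power of $z$ in its class modulo $\Z$. As $\gamma_1$ is arbitrary, we obtain the rank one identity
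\begin{equation}\label{intertwine}
\varphi_{n+1}Y_1(z)=Y_1(z)\varphi_n\qquad(n\in\Z).
\end{equation}
By \eqref{ope}, the family $(-1)^n\Res Y_{2p}|_{\F_n}$ also satisfies \eqref{intertwine}. It maps $|{-1}\rangle$ to $-|2p-1\rangle$.

We show that an $L_0$-preserving solution $\varphi'$ of \eqref{intertwine} with $\varphi'|{-1}\rangle=0$ is zero. The vector $\varphi'|n\rangle$ lies at level $k=-n-1$ in $\F_{n+2p}$. So it vanishes for $n\geq-1$. For $n<-1$, equation \eqref{intertwine} gives
\[
\langle2p-1|Y_1(z_1)\cdots Y_1(z_k)\varphi'|n\rangle=\langle2p-1|\varphi'_{-1}Y_1(z_1)\cdots Y_1(z_k)|n\rangle=0.
\]
The first $k$ power sums in $k$ variables are algebraically independent, so this correlator separates the vectors of level $k$. Hence $\varphi'|n\rangle=0$ for all $n$. For the same reason, the coefficients of $Y_1(z_1)\cdots Y_1(z_k)|n-k\rangle$, $k\geq0$, span $\F_n$. So $\varphi'=0$.

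Thus $\varphi_n=c(-1)^n\Res Y_{2p}$ for a constant $c$. The $SL_2$-module $\M^u=\Sigma_0$ has nonzero weights, so $c\neq0$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{lemm}\label{allreps}
For restricted $\nu$, the $G$-module $(L(\nu)\otimes\M)^u$ contains every $\R_\beta$.
\end{lemm}

\begin{proof}
Let $\gamma=\nu-p\beta$. Then $\gamma-\rho_p$ is antidominant, so $\Delta_{\gamma-\delta}>\Delta_\gamma$ for every nonzero $\delta\in\sum_i\Z_{\geq0}\alpha_i^\vee$. Hence $\M[\Delta_\gamma]^{u^-}$ has no vectors of weight $-\gamma+\delta$. It follows that the $u$-module generated by $|\gamma\rangle$ is simple, that is, $\mathfrak m_\nu|\gamma\rangle=0$. By Lemma \ref{projection}, $|\gamma\rangle$ gives a vector of weight $\beta$ in $(L(\nu)\otimes\M)^u$. Taking $\delta=p\alpha_i$ shows that it is a highest weight vector.
\end{proof}

\begin{thm}\label{bundle}
For every $\chi\in P^\vee$ there is an isomorphism of $B$-modules
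\[
V_\chi\simeq(\C_\chi\otimes\M)^{u^{\leq0}}
\]
that is a scalar on each Fock component.
\end{thm}

\begin{proof}
The two sides are the same weight module. By Proposition \ref{long} and (Q2), the Chevalley generators on the right are $f_i'=s_i(\gamma)f_i$ on $\F_\gamma$, with $s_i(\gamma)\neq0$.

A nonzero $y\in\mathcal U(\mathfrak n_-)$ acts nontrivially on the $\mu$-weight space of some $\R_\beta$, for any given $\mu$. To see this, apply $y$ to the product of a highest and a lowest weight vector in $\R_{\beta'+\mu}\otimes\R_{\beta'}^*$, with $\beta'$ large. For restricted $\chi$, the right side contains every $\R_\beta$ as a $B$-submodule, by Lemmas \ref{projection} and \ref{allreps}. Every $\F_\gamma$ occurs for some restricted $\chi$. So, for $i\neq j$, the monomials $f_i^af_jf_i^b$ with $a+b=1-c_{ij}$ satisfy only one linear relation on $\F_\gamma$, up to a scalar.

Both $f$ and $f'$ satisfy the Serre relation, in which all coefficients are nonzero. Hence the factors by which $f'$ rescales these monomials all agree. Comparing $b=0$ with $b=1$ gives
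\[
s_i(\gamma+p\alpha_j)s_j(\gamma)=s_j(\gamma+p\alpha_i)s_i(\gamma).
\]
Therefore $s_i(\gamma)=t(\gamma+p\alpha_i)/t(\gamma)$ for a nowhere vanishing function $t$. Multiplication by $t(\gamma)$ on $\F_\gamma$ is the required isomorphism.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The functor $\Psi$ is exact because $\M$ is projective. We have
\begin{equation}\label{simple}
\Psi(L(\nu+p\beta))=\R_\beta^{[1]}\otimes(L(\nu)\otimes\M)^u,
\end{equation}
which is nonzero by Lemma \ref{allreps}. So $\Psi$ is faithful. Part (1) follows from Theorem \ref{bundle} and Lemma \ref{compare}, applied to each $\M[\Delta]$.

For restricted $\nu$, Lemma \ref{compare} identifies $\Phi_\nu$ with the map $(H^0_\zeta(\nu)\otimes\M)^u\to V_\nu$ of Lemma \ref{projection}, up to the scalars $t(\gamma)$. By that lemma and Proposition \ref{Waction} (2), this map is injective with image $\Ker(\mathfrak a_\nu)$. It sends $\Psi(L(\nu))$ onto the $W(p)_Q$-submodule $\mathcal L_\nu$. Both subspaces are graded by the Fock components, so the scalars do not affect them. With Lemma \ref{allreps}, this proves (2).

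Let $w\in\mathcal W_0$. The space $U^+\F$ is a $U$-submodule of $\M$, because $\F$ is stable under $U^-$. By Proposition \ref{Waction} (1) and (Q4), $w_n$ acts on it by a $U$-endomorphism. Since $\M$ is injective, this extends to a homogeneous $U$-endomorphism $\tilde w_n$ of $\M$.

The isomorphism of Theorem \ref{bundle} commutes with $w_n$, and that of Lemma \ref{compare} is natural in $M$. So under (1), $w_n$ acts on $H^n(\xi_\chi)$ as $1\otimes\tilde w_n$. Hence $\Psi(N)$ is a $G\times\mathcal W_0$-submodule for every submodule $N$ of $H^n_\zeta(\chi)$. On a subquotient \eqref{simple}, $\tilde w_n$ acts on the second factor, which is $\mathcal L_\nu$, and it acts there as $w_n$. This proves (3).
\end{proof}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm1}]
Since $\mathcal L_\nu$ contains every irreducible $G$-module, so does $\R_\beta\otimes\mathcal L_\nu$. The first two claims therefore follow from the Main Theorem, and the vanishing follows from (Q4).

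For dominant $\chi$, the character of $H^0(\xi_\chi)$ is then the Euler characteristic. By Weyl's formula, the coefficient of $\ch\R_\beta$ in it is
\[
\sum_{\sigma\in W}(-1)^{l(\sigma)}\ch\F_{\chi-p(\sigma(\beta+\rho)-\rho)}.
\]
It remains to substitute $\ch\F_\gamma=q^{|\gamma-\rho_p|^2/2p}/\eta(q)^l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(1) By the Main Theorem, both $\mathcal L_\nu$ and $H^0(\xi_\nu)/\mathcal L_\nu$ contain every $\R_\beta$. So $\mathcal L_\nu$ cuts out a nonzero proper submodule of each summand and of each multiplicity space. In the example, the contravariant form on the zero weight space of the Weyl module has determinant $[2]^2-1=[3]=0$. So $H^0_\zeta(\rho)$ is reducible.

(2) Number a subdiagram of type $A_3$ as $1,2,3$, with $2$ in the middle. Put $\nu=(p-1)\omega_2$ and $\sigma=\sigma_2\sigma_1\sigma_3$. Then
\[
\chi:=\sigma(\nu+\rho)-\rho=\nu-\alpha_1-\alpha_3-(p+2)\alpha_2,\qquad\chi_2=-p-3.
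\]
Let $\Ind'$ be induction from $B_\zeta$ to the minimal parabolic subalgebra attached to $\alpha_2$. By the rank one theory \cite{APW,A}, $\Ind'\C_\chi=0$, and $R^1\Ind'\C_\chi$ is the Weyl module of dimension $p+2$ with highest weight $\chi+(p+2)\alpha_2$. Its socle is $\Ind'\C_{\chi+p\alpha_2}$, of dimension $p-2>0$. Induction in stages gives an embedding
\[
H^0_\zeta(\chi+p\alpha_2)\hookrightarrow H^1_\zeta(\chi).
\]
The weight $\chi+p\alpha_2$ has coordinates $(0,p-3,0)$ on the subdiagram and non-negative coordinates elsewhere. So $H^1_\zeta(\chi)\neq0$.

By Theorem \ref{thm1}, every summand of $H^1(\xi_\chi)$ is nonzero. On the other hand, \cite[Conjecture 4.7]{S1} predicts $H^1(\xi_\chi)\simeq H^{1-l(\sigma)}(\xi_\nu)=0$.
\end{proof}

\appendix
\section{A proof of Lemma \ref{area}}

For $k\geq1$, let $B_k=\sum_JX_i(J_-)X_i(J_+)$, where $J$ runs over the $2^{k-1}$ dyadic subintervals of length $2^{1-k}|I|$. By Lemma \ref{bounded} and \eqref{holder},
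\begin{equation}\label{A1}
\|B_k\|\leq C|I|,\qquad\|B_kv\|_s\leq C2^{2ks}|I|^{1-2s}\|v\|_s.
\end{equation}

Since $p_i=2$, the current $S_i$ is a free fermion field, up to a factor of modulus one. So $B_k$ is quadratic in anticommuting creation and annihilation operators, with a kernel of $L^2$-norm at most $2^{-k/2}|I|$. Such an operator is bounded by a constant times the $L^2$-norm of its kernel times $\mathcal N+2$, where $\mathcal N$ counts particles and holes; this is the standard number operator estimate \cite{GJ}. On $\HH_\gamma$ we have $\mathcal N\leq C(1+|L_0|)$. Hence $B_k$ has norm at most $C2^{-k/2}|I|E$ on the vectors of conformal weight at most $E$, for $E\geq1$.

The component of $v$ of conformal weight greater than $E$ has norm at most $CE^{-s}\|v\|_s$. This follows by averaging $\|T(t)v-v\|^2$ over $0<t<1/E$. Taking $E=2^{k/4}$ and using the first bound in \eqref{A1}, we obtain
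\begin{equation}\label{A2}
\|B_kv\|\leq C2^{-ks/4}|I|\,\|v\|_s.
\end{equation}
Now combine \eqref{A2} with the second bound in \eqref{A1}, using \eqref{interp} with $\vartheta=1/10$. This gives
\[
\|B_kv\|_{s/10}\leq C2^{-ks/40}|I|^{4/5}\|v\|_s.
\]
So $\zeta_i\sum_kB_k$ converges and is $O(|I|^{4/5})$.

The squares $J_-\times J_+$ tile the triangle $\theta_1<\theta_2$ in $I^2$ up to a null set. Hence the matrix elements of $X_i^{(2)}(I)$ are the integrals of $\zeta_iS_i(z_1)z_1S_i(z_2)z_2$ over this triangle. The relation in Lemma \ref{area} thus holds on $\F$. By \eqref{interp}, every $v$ with $\|v\|_s<\infty$ is a limit of vectors of $\F$ for $\|\cdot\|_{s/2}$, so the relation holds on $\D$. \qed

\end{document}
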